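\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\av}[1]{\left\langle#1\right\rangle}
\newcommand{\dv}{\operatorname{div}_{\rho}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\uloc}{\mathrm{ul}}

\begin{document}

\title[The 3D Kuramoto-Sivashinsky equation]{Global well-posedness of the three-dimensional Kuramoto-Sivashinsky equation}
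\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three dimensional Kuramoto-Sivashinsky equation is globally well-posed on every torus, for arbitrary initial data, and has a compact global attractor. No stirring is needed, and the result persists when any smooth transport flow is added. Without a flow, we also bound the time-averaged energy density independently of the periods and obtain global smooth solutions on $\R^3$. The proofs rest on a Riccati inequality for a variational substitute for the maximum of the Laplacian of the solution.
\end{abstract}

\maketitle

\section{Introduction}
Let $\T^3=[0,L_1]\times[0,L_2]\times[0,L_3]$ be a periodic box with arbitrary sides, and let $v$ be a smooth vector field on it. We consider real solutions of
\begin{align}\label{e:KS}
\partial_t\phi+v\cdot\nabla\phi+\frac12|\nabla\phi|^2+\Delta^2\phi+\Delta\phi=0\,,\qquad \phi(0)=\phi_0\,.
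\end{align}
The case of main interest is $v=0$, the classical Kuramoto-Sivashinsky equation of flame fronts and phase turbulence.

In one dimension the nonlinearity drops out of the $L^2$ estimate for $\partial_x\phi$. Solutions are therefore global \cite{Tad}, and their long time bounds have been studied in depth \cite{NST,GO,Otto,GJO,IKX}. In higher dimensions this cancellation is lost, and the bi-Laplacian has no maximum principle to replace it. In two dimensions global solutions have been constructed on thin or strongly anisotropic domains \cite{ST,BKRZ,KM}, and for small data with at most one growing mode in each direction \cite{AM1,AM2}. Regularity criteria in dimensions two and three can be found in \cite{LRY}. The large data problem is described as open in dimension greater than one in the recent papers \cite{AMM,TM}.

Another line of work obtains global solutions by stirring. Feng and Mazzucato \cite{FM} used flows with small dissipation time, and Coti Zelati, Dolce, Feng and Mazzucato \cite{CDFM} used strong shear flows, both in two dimensions. In three dimensions Feng, Shi and Wang \cite{FSW} introduced planar helical flows. They proved global existence when $L_3<2\pi$ and the amplitude of the flow is large in terms of the initial data. In these works the flow damps the solution towards a function of at most one variable. Our main result is that no such help is needed.

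\begin{theorem}\label{t:main}
Let $L_1,L_2,L_3>0$, and let $v$ be any smooth vector field on $\T^3$, possibly zero. For every $\phi_0\in L^2(\T^3)$, equation \eqref{e:KS} has a unique solution
\[
\phi\in C([0,\infty);L^2(\T^3))\cap C^\infty((0,\infty)\times\T^3)\,.
\]
It belongs to $L^2(0,T;H^2)$ for all $T<\infty$ and depends continuously on $\phi_0$. With $\bar\phi$ denoting the spatial mean,
\begin{align}\label{e:universal}
\norm{\phi(t)-\bar\phi(t)}_{L^2}\leq C\Big(1+\frac1t\Big)\,,\qquad t>0\,,
\end{align}
where $C$ depends on the periods and on $v$, but not on $\phi_0$. The semigroup $\phi_0\mapsto\phi(t)-\bar\phi(t)$ has a compact global attractor in the mean free subspace of $L^2(\T^3)$.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item[(1)] Taking for $v$ a planar helical flow, we see that Theorem 1.1 of \cite{FSW} holds without any condition on $L_3$, on the amplitude, or on the profile of the flow.
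\item[(2)] All our theorems contain the corresponding statements in dimensions one and two, since the data and the flow may be independent of some variables. We make no claim in dimensions $d\geq4$. The constants in Section~\ref{s:coercive} depend on the dimension in an essential way.
\end{itemize}
\end{remark}

The method also gives information on large boxes. Numerical simulations suggest that the time-averaged energy per unit volume stays bounded as the box grows. This conjecture is discussed for one dimension in \cite{GJO}, and the one dimensional bounds of \cite{Otto,GJO,IKX} all grow with the period. We prove it in three dimensions.

\begin{theorem}\label{t:extensive}
There is an absolute constant $C_*$ such that, for $v=0$, all periods $L_1,L_2,L_3$ and all $\phi_0\in L^2(\T^3)$,
\[
\limsup_{T\to\infty}\frac{1}{TL_1L_2L_3}\int_0^T\int_{\T^3}|\nabla\phi|^2\,dx\,dt\leq C_*\,.
\]
\end{theorem}

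The same estimates allow the periods to tend to infinity. Write $C_b^\infty(\R^3)$ for the smooth functions that are bounded together with all their derivatives.

\begin{theorem}\label{t:R3}
Let $v=0$ and $\phi_0\in C_b^\infty(\R^3)$. Then \eqref{e:KS} has a unique smooth solution on $[0,\infty)\times\R^3$ that is bounded, together with all its derivatives, on $[0,T]\times\R^3$ for every $T<\infty$.
\end{theorem}

Let us describe the idea. Smooth solutions of $\partial_t\phi+\frac12|\nabla\phi|^2=0$ satisfy $(\partial_t+\nabla\phi\cdot\nabla)\Delta\phi=-|\nabla^2\phi|^2$, which gives the classical one-sided bound $\Delta\phi\leq 3/t$ of Oleinik type. The bi-Laplacian destroys this pointwise argument. We replace the maximum of a function $F$ by
\begin{align}\label{e:Lambda}
\Lambda(F)=\sup\Big\{\int_{\T^3}\Big(F\rho-\frac{(\Delta\rho)^2}{\rho}\Big)dx\ :\ \rho\in C^\infty(\T^3),\ \rho>0,\ \int_{\T^3}\rho\,dx=1\Big\}
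\end{align}
and show that $\lambda(t)=\Lambda(\frac25\Delta\phi(t))$ satisfies $\lambda'\leq C-c\lambda^2$. Although $\lambda$ is a one-sided quantity, it controls the $L^2$ norm of $\phi-\bar\phi$, which is subcritical.

Several ingredients have their origin elsewhere. The definition \eqref{e:Lambda} is modelled on Perelman's $\lambda$-functional for the Ricci flow \cite{Per}, with a second order penalty in place of the Fisher information. The view of the Kuramoto-Sivashinsky equation as a perturbation of the inviscid Burgers equation, whose nonlinearity acts coercively, is that of \cite{GO,Otto}. To find the sign of $\lambda'$ we add divergences until the integrand is pointwise nonnegative, in the spirit of the systematic integration by parts of J\"ungel and Matthes \cite{JM}. That an $L^2$ bound suffices for continuation is known, and is used in \cite{FM,FSW}.

Below, $C$ and $c$ are positive constants whose values may change between occurrences, and $\bar F$ is the mean of $F$ over $\T^3$. For a symmetric $3\times3$ matrix $S$ we write $S^\circ=S-\frac13(\tr S)I$, $|S|^2=S:S$ and $S(p,q)=p\cdot Sq$. All decimal numbers are exact.

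Section~\ref{s:coercive} contains the key weighted inequality, which does not involve the equation. In Section~\ref{s:global} we derive the Riccati inequality from it and prove Theorem~\ref{t:main}. Theorems~\ref{t:extensive} and~\ref{t:R3} are proved in Section~\ref{s:uniform}.

\section{A weighted coercivity inequality in three dimensions}\label{s:coercive}
Let $\rho>0$ be a smooth function on $\T^3$ with integral one, and write $\av{F}=\int_{\T^3}F\rho\,dx$. We set
\begin{align*}
p=\nabla\log\rho\,,\quad P=|p|^2\,,\quad H=\nabla^2\log\rho\,,\quad g=\frac{\Delta\rho}{\rho}=\tr H+P\,,
\end{align*}
and
\begin{align*}
\xi=\nabla g\,,\qquad m=p\cdot\xi\,,\qquad \ell=\Delta g+m\,.
\end{align*}
For a $C^1$ vector field $J$ let $\dv J=\operatorname{div}J+p\cdot J$, so that $\av{\dv J}=0$. We have $\nabla P=2Hp$, $\dv p=g$ and $\dv\xi=\ell$. In particular,
\begin{align}\label{e:basic}
\av{\Delta F}=\av{gF}\,,\qquad \av{F\ell}=-\av{\nabla F\cdot\xi}\,,\qquad \av{g^3+2gm}=\av{g^4+3g^2m}=0\,.
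\end{align}
For a smooth function $W$ on $\T^3$ define
\begin{align*}
\cD=\av{\ell^2-m^2+\tfrac32g|\xi|^2+\tfrac54|\nabla^2W|^2}\,,\qquad
\cE=\av{\ell^2+g^4+P^4+|\nabla^2W|^2}\,,
\end{align*}
and $\cR=\av{g\,p\cdot\nabla(\Delta W-g^2)}$. The quantity $\cD$ will appear as the dissipation of $\lambda$.

\begin{proposition}\label{p:coercive}
There is an absolute constant $c_0>0$ such that, for all periods and all $\rho$ and $W$ as above,
\begin{align}\label{e:coercive}
\cD\geq c_0\cE-\tfrac{301}{300}\cR\,.
\end{align}
\end{proposition}

The following special case is the one behind Theorem~\ref{t:main}.

\begin{corollary}\label{c:coercive}
If $\Delta W=g^2-\lambda$ for a constant $\lambda$, then $\cD\geq c_0\cE\geq c_0\lambda^2/9$.
\end{corollary}

Indeed, $\cR=0$ in this case, and $|\lambda|=|\av{g^2-\Delta W}|\leq3\cE^{1/2}$.

The proof of the proposition uses the tensors
\begin{align*}
V=\tfrac12(p\otimes\xi+\xi\otimes p)\,,\quad Y=(\nabla^2g-\tfrac12V)^\circ\,,\quad G=\frac{\nabla^2\rho}{\rho}=H+p\otimes p\,,\quad \Sigma=gG+V\,,
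\end{align*}
and the scalars $\omega=\tr\Sigma=g^2+m$ and $\kappa=P|\xi|^2-m^2$. Note that $|V|^2=m^2+\frac12\kappa$ and $|V^\circ|^2=\frac23m^2+\frac12\kappa$.

\begin{lemma}\label{l:identities}
For every smooth function $f$ one has
\begin{align}
\av{\ell^2}&=\av{\tfrac32|Y|^2-\tfrac32g|\xi|^2+\tfrac34m^2-\tfrac3{16}\kappa}\,,\label{e:I1}\\
-\av{fY(p,p)}&=\av{fgm+m\,p\cdot\nabla f+fH(p,\xi)-\tfrac13\nabla(fP)\cdot\xi}\,,\label{e:I2}\\
\av{\omega^2}&=\av{\tfrac13g^4+m^2}\,,\label{e:I3}\\
\av{|\Sigma|^2}&=\av{\omega^2+\tfrac12\kappa+g^2P^2-\tfrac32g^3P-gPm}\,,\label{e:I4}\\
\av{\Sigma:\nabla^2W}&=\av{\omega\Delta W}=\tfrac23\av{g^4}-\cR\,.\label{e:I5}
\end{align}
\end{lemma}

\begin{proof}
Put $X=\nabla^2g$ and $y=\Delta g$. Then
\[
\dv(y\xi-X\xi)=y^2-|X|^2+ym-X(p,\xi)\,,\qquad \dv(|\xi|^2p)=g|\xi|^2+2X(p,\xi)\,.
\]
Since $|Y|^2=|X|^2-\frac13y^2-X(p,\xi)+\frac13ym+\frac14|V^\circ|^2$, we obtain
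\[
\ell^2-\tfrac32|Y|^2=\tfrac32\dv(y\xi-X\xi+|\xi|^2p)-\tfrac32g|\xi|^2+m^2-\tfrac38|V^\circ|^2\,,
\]
which gives \eqref{e:I1}. Identity \eqref{e:I2} follows from \eqref{e:basic} and
\[
Y(p,p)=X(p,p)-\tfrac13P\ell\,,\qquad \dv(fmp)=fgm+m\,p\cdot\nabla f+fX(p,p)+fH(p,\xi)\,.
\]
Identity \eqref{e:I3} is immediate from \eqref{e:basic}. For \eqref{e:I4} we compute
\begin{align*}
\dv\big(g^2(Gp-gp)\big)&=g^2\big(|G|^2-g^2-G(p,p)+gP\big)+2gG(p,\xi)-2g^2m\,,\\
\dv(g^2Pp)&=g^3P+2gPm+2g^2G(p,p)-2g^2P^2\,.
\end{align*}
Adding half of the second line to the first and averaging gives
\[
\av{g^2|G|^2+2gG(p,\xi)}=\av{\tfrac13g^4+g^2P^2-\tfrac32g^3P-gPm}\,,
\]
and it remains to add $\av{|V|^2}$. Finally, $\rho\Sigma$ is the symmetric part of $\nabla(g\nabla\rho)$ and $\rho\omega=\operatorname{div}(g\nabla\rho)$. Two integrations by parts give the first equality in \eqref{e:I5}. Moreover $\av{\omega\Delta W}=-\av{g\,p\cdot\nabla\Delta W}=-2\av{g^2m}-\cR$, which gives the second.
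\end{proof}

We now fix four multipliers. With $z=g-P/2$ and $z_-=\max(-z,0)$, let
\begin{equation}\label{e:multipliers}
\begin{aligned}
f&=0.4\,g-0.08\,P\,,& b&=0.32\,P^2+0.2\,Pz+0.7\,z|z|\,,\\
a&=0.4\,(P^2-Pz+z^2)\,,\qquad& e&=0.04\,P^3-0.5\,P^2z-0.66\,Pz_-^2-0.45\,z^3\,.
\end{aligned}
\end{equation}
They are homogeneous $C^1$ functions of $(g,P)$, and subscripts will denote their partial derivatives in these variables. Define
\begin{equation}\label{e:Q}
\begin{aligned}
Q={}&(b_g+0.75\,g)|\xi|^2-0.45\,m^2-0.35375\,\kappa+(2b_P+0.2\,g+0.04\,P)H(p,\xi)-0.24\,mH(p,p)\\
&+0.6\,g^2m+0.592\,g^4+0.18\,g^3P-0.12\,g^2P^2-\tfrac12b^2-\tfrac12f^2P^2\,.
\end{aligned}
\end{equation}
This is what remains of the integrand of $\cD$ after completing squares. The coefficients in \eqref{e:multipliers} are chosen to make the next lemma true.

\begin{lemma}\label{l:pointwise}
There is an absolute constant $c_1>0$ such that $Q+\dv(aHp+ep)\geq c_1P^4$ at every point.
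\end{lemma}

We assume this for the moment and deduce the proposition.

\begin{proof}[Proof of Proposition~\ref{p:coercive}]
Applying \eqref{e:I1} to one half of $\av{\ell^2}$ gives
\begin{align}\label{e:D1}
\cD=\av{\tfrac12\ell^2+\tfrac34|Y|^2+\tfrac54|\nabla^2W|^2+\tfrac34g|\xi|^2-\tfrac58m^2-\tfrac3{32}\kappa}\,.
\end{align}
We treat the first three terms in turn. By \eqref{e:basic},
\begin{align}\label{e:D2}
\tfrac12\av{\ell^2}=\tfrac12\av{(\ell+b)^2}+\av{b_g|\xi|^2+2b_PH(p,\xi)-\tfrac12b^2}\,.
\end{align}
Next, $|Y+f(p\otimes p)^\circ|^2\geq0$ yields $\frac34|Y|^2\geq-\frac32fY(p,p)-\frac12f^2P^2$. We use \eqref{e:I2} with
\[
p\cdot\nabla f=0.4\,m-0.16\,H(p,p)\,,\qquad \nabla(fP)=0.4\,P\xi+(0.8\,g-0.32\,P)Hp
\]
and find
\begin{align}\label{e:D3}
\tfrac34\av{|Y|^2}\geq\av{0.4\,m^2-0.2\,\kappa+\tfrac32fgm+(0.2\,g+0.04\,P)H(p,\xi)-0.24\,mH(p,p)-\tfrac12f^2P^2}\,.
\end{align}
For the third term, note that $0.77^2<4\cdot1.248\cdot0.12$ and $0.49^2<4\cdot0.416\cdot0.145$. By Young's inequality,
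\begin{align*}
1.248\,|\nabla^2W|^2&=1.248\,|(\nabla^2W)^\circ|^2+0.416\,(\Delta W)^2\\
&\geq0.77\,\Sigma^\circ:\nabla^2W-0.12\,|\Sigma^\circ|^2+0.49\,\omega\Delta W-0.145\,\omega^2\,.
\end{align*}
By \eqref{e:I5}, the terms linear in $W$ have average $\frac{301}{300}(\frac23\av{g^4}-\cR)$. The other two terms add up to $-0.12|\Sigma|^2-0.105\,\omega^2$, to which we apply \eqref{e:I3} and \eqref{e:I4}. As $\frac{301}{450}-0.075>0.593$, we get
\begin{equation}\label{e:D4}
\begin{aligned}
\tfrac54\av{|\nabla^2W|^2}\geq{}&0.002\av{|\nabla^2W|^2}-\tfrac{301}{300}\cR\\
&+\av{0.593\,g^4-0.225\,m^2-0.06\,\kappa-0.12\,g^2P^2+0.18\,g^3P+0.12\,gPm}\,.
\end{aligned}
\end{equation}
We insert \eqref{e:D2}--\eqref{e:D4} in \eqref{e:D1} and use $\frac32f+0.12\,P=0.6\,g$. The result is
\[
\cD+\tfrac{301}{300}\cR\geq\av{\tfrac12(\ell+b)^2+0.002\,|\nabla^2W|^2+0.001\,g^4}+\av{Q}\,.
\]
Lemma~\ref{l:pointwise} gives $\av{Q}\geq c_1\av{P^4}$. Since $b^2\leq C(g^4+P^4)$, the right hand side is at least $c_0\cE$.
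\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:pointwise}]
We have $\operatorname{div}(Hp)=|H|^2+p\cdot\nabla(g-P)$, and hence
\begin{equation}\label{e:flux}
\dv(aHp+ep)=a\big(|H|^2+m-H(p,p)\big)+a_gH(p,\xi)+2a_P|Hp|^2+eg+e_gm+2e_PH(p,p)\,.
\end{equation}
So the claim is an algebraic inequality for arbitrary vectors $p,\xi$ and an arbitrary symmetric matrix $H$, with $g=\tr H+P$. Both sides are continuous, and are multiplied by $\tau^8$ under $(p,H,\xi)\mapsto(\tau p,\tau^2H,\tau^3\xi)$. We may therefore assume $P=1$.

Write $\xi=mp+k$ and $Hp=hp+j$, with $k$ and $j$ orthogonal to $p$. Then $\kappa=|k|^2$, $H(p,p)=h$ and $H(p,\xi)=mh+k\cdot j$. The block of $H$ on the plane $p^\perp$ has trace $g-1-h$, so that
\begin{align}\label{e:block}
|H|^2\geq h^2+2|j|^2+\tfrac12(g-1-h)^2\,.
\end{align}
The multipliers are now functions of $z=g-\frac12$, and $a\geq0.3$. With a prime denoting $d/dz$, Euler's relation gives $a_P=2a-ga'$, $b_P=2b-gb'$ and $e_P=3e-ge'$. From \eqref{e:Q}, \eqref{e:flux} and \eqref{e:block} we obtain
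\begin{equation}\label{e:forms}
\begin{aligned}
Q+\dv(aHp+ep)\geq{}&(m,h,1)\,M\,(m,h,1)^{T}\\
&+\big(M_{11}|k|^2+2M_{12}\,k\cdot j+M_{22}|j|^2\big)\\
&+\big(0.09625\,|k|^2+0.24\,k\cdot j+\tfrac12a|j|^2\big)\,,
\end{aligned}
\end{equation}
where $M=M(z)$ is the symmetric matrix with entries
\begin{gather*}
M_{11}=b'+0.75\,g-0.45\,,\qquad 2M_{12}=4b-2gb'+0.2\,g-0.2+a'\,,\qquad M_{22}=5.5\,a-2ga'\,,\\
2M_{13}=0.6\,g^2+a+e'\,,\qquad 2M_{23}=6e-2ge'-ga\,,\\
M_{33}=0.592\,g^4+0.18\,g^3-0.12\,g^2-\tfrac12b^2-\tfrac12f^2+\tfrac12a(g-1)^2+ge\,.
\end{gather*}
The last line of \eqref{e:forms} is nonnegative, because $0.09625\cdot0.15>0.12^2$. We claim that $M$ is positive definite for every $z$. Put $\delta=M_{11}M_{22}-M_{12}^2$, so that
\[
\det M=M_{33}\,\delta-M_{22}M_{13}^2+2M_{12}M_{13}M_{23}-M_{11}M_{23}^2\,.
\]

\emph{The case $z\geq0$.} Here
\begin{align*}
M_{11}&=0.125+2.15z\,,& M_{13}&=0.025+0.1z-0.175z^2\,,\\
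M_{12}&=0.29\,,& M_{23}&=0.27-1.1z+0.775z^2-0.2z^3\,,\\
M_{22}&=2.6-2.2z+0.6z^2\,,& M_{33}&=0.0411-0.261z+0.664z^2+0.599z^3+0.097z^4\,.
\end{align*}
This gives $\delta=0.2409+z(5.315-4.655z+1.29z^2)$ and
\begin{align*}
\det M={}&0.00307849+0.0611716z-0.4176329z^2+1.9112331z^3\\
&+3.299676675z^4-3.50614875z^5+0.9643z^6+0.03913z^7\\
\geq{}&0.003+z(0.06-0.42z+1.9z^2)+z^4(3.29-3.51z+0.96z^2)\,.
\end{align*}
The three quadratics in parentheses have negative discriminant. Thus $M_{11}$, $\delta$ and $\det M$ are positive.

\emph{The case $z=-s\leq0$.} Here
\begin{align*}
M_{11}&=0.125+0.65s\,,& M_{13}&=0.025+0.56s-0.175s^2\,,\\
M_{12}&=0.29-1.4s\,,& M_{23}&=0.27+0.44s+0.115s^2+0.2s^3\,,\\
M_{22}&=2.6+2.2s+0.6s^2\,,& M_{33}&=0.0411+0.261s+0.782s^2-0.219s^3+0.097s^4\,.
\end{align*}
This gives $\delta=0.2409+s(2.777-0.455s+0.39s^2)>0$ and
\begin{align*}
\det M={}&0.00307849+0.1009256s-0.4834927s^2+1.0758279s^3\\
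&-0.755216325s^4+0.31792275s^5-0.08482s^6+0.01183s^7\,.
\end{align*}
Each coefficient is larger than the corresponding coefficient of the nonnegative polynomial
\begin{align*}
&0.09\,s(s^2-2.8s+1)^2+0.0118\,s^3(s^2-3.6s+3)^2\\
&\qquad=0.09s-0.504s^2+0.9918s^3-0.75888s^4+0.313728s^5-0.08496s^6+0.0118s^7\,.
\end{align*}
Again $M_{11}$, $\delta$ and $\det M$ are positive.

The claim follows from Sylvester's criterion. In particular the second line of \eqref{e:forms} is nonnegative. The first term on the right of \eqref{e:forms} is at least $\det M/\delta$. This is a positive continuous function of $z$ that tends to infinity as $|z|\to\infty$, so it has a positive minimum $c_1$.
\end{proof}

\section{Global existence of the 3D Kuramoto-Sivashinsky equation on the torus}\label{s:global}
We begin with the local theory, regarding periodic functions as functions on $\R^3$. Let $\norm{F}_{\uloc}=\sup_x\norm{F}_{L^2(B(x,1))}$. For $0<t\leq1$ the kernel $K_t$ of $e^{-t(\Delta^2+\Delta)}$ satisfies
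\[
|\nabla^nK_t(x)|\leq C_nt^{-(3+n)/4}(1+t^{-1/4}|x|)^{-4}\,,
\]
because the rescaled symbols $e^{-|\zeta|^4+\sqrt t|\zeta|^2}$ are bounded in the Schwartz class. Hence
\begin{align}\label{e:kernel}
\norm{\nabla^nK_t*F}_{L^\infty}\leq C_nt^{-n/4}\norm{F}_{L^\infty}\,,\qquad
\norm{\nabla K_t*F}_{L^\infty}\leq Ct^{-5/8}\norm{F}_{\uloc}\,.
\end{align}
For $\phi_0\in C_b^\infty(\R^3)$, the usual contraction argument in Duhamel's formula gives a unique local solution with bounded gradient. The length of its time interval, and the bound on its gradient, depend only on $\norm{\nabla\phi_0}_{L^\infty}$ and $\norm{v}_{L^\infty}$. By induction, placing two derivatives on the kernel at each step, a bound on $\nabla\phi$ gives bounds on all higher derivatives. These hold up to the initial time with constants depending on $\phi_0$, and after any positive delay with constants depending only on the delay, on $v$ and on the gradient bound. The next lemma reduces the gradient bound to an $L^2$ bound.

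\begin{lemma}\label{l:gradient}
Let $\phi$ be such a solution on $[0,T]$, where $T\leq1$. Suppose that $N\geq1$ and that $\inf_{\mu\in\R}\norm{\phi(t)-\mu}_{\uloc}\leq N$ for all $t\in[0,T]$. Then
\[
\norm{\nabla\phi(t)}_{L^\infty}\leq CN^6t^{-5/8}\,,\qquad 0<t\leq T\,,
\]
where $C$ depends only on $\norm{v}_{L^\infty}$.
\end{lemma}

\begin{proof}
Let $B=\sup_{0<t\leq T}t^{5/8}\norm{\nabla\phi(t)}_{L^\infty}$. It is finite, and we may assume $B\geq1$. For $0<\theta\leq\frac12$, Duhamel's formula on $[(1-\theta)t,t]$ and \eqref{e:kernel} give
\[
\norm{\nabla\phi(t)}_{L^\infty}\leq CN(\theta t)^{-5/8}+C(\theta t)^{3/4}\big(B^2t^{-5/4}+Bt^{-5/8}\big)\,.
\]
Thus $B\leq CN\theta^{-5/8}+C\theta^{3/4}B^2$. Choosing $\theta=cB^{-4/3}$ with $c$ small, we get $B\leq CNB^{5/6}+B/2$.
\end{proof}

We next identify the maximizer in \eqref{e:Lambda}. The argument is the familiar continuation of stable solutions up to a turning point, as in \cite{CR}.

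\begin{lemma}\label{l:maximizer}
For $F\in C^\infty(\T^3)$, the supremum in \eqref{e:Lambda} is attained at a smooth positive density $\rho$, and $g=\Delta\rho/\rho$ satisfies
\begin{align}\label{e:EL}
F=2\Delta g-g^2+\Lambda(F)\,.
\end{align}
\end{lemma}

\begin{proof}
Let $S$ be the set of $\lambda\in\R$ for which
\begin{align}\label{e:branch}
-2\Delta g+g^2=\lambda-F
\end{align}
has a smooth solution $g$ such that the operator $-\Delta+g$ is nonnegative. If $\lambda>\max F$, the constants $\sqrt{\lambda-\max F}$ and $\sqrt{\lambda-\min F}$ are an ordered pair of sub- and supersolutions. There is then a positive solution, and $\lambda\in S$.

Let $\lambda\in S$. Integrating \eqref{e:branch} gives $\overline{g^2}=\lambda-\bar F$, so $S$ is bounded below. Testing \eqref{e:branch} with $g$ and using $\int(|\nabla g|^2+g^3)\geq0$ gives
\[
\int_{\T^3}|\nabla g|^2\,dx\leq\int_{\T^3}(\lambda-F)g\,dx\,.
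\]
For bounded $\lambda$, then, $g$ is bounded in $H^1$ and $g^2$ in $L^3$. By elliptic regularity $g$ is bounded in $W^{2,3}$, and then in every $C^n$. Hence $S$ is closed.

Take $\lambda=\min S$, with a corresponding solution $g$. The linearization of \eqref{e:branch} is $2(-\Delta+g)$. If its lowest eigenvalue were positive, the implicit function theorem would produce smaller elements of $S$. So this eigenvalue is zero. Its eigenfunction $\rho$, normalized to have integral one, is smooth and positive and satisfies $\Delta\rho=g\rho$. For any admissible $\tilde\rho$, with $\tilde g=\Delta\tilde\rho/\tilde\rho$, equation \eqref{e:branch} gives
\[
\int_{\T^3}(F-\tilde g^2)\tilde\rho\,dx=\lambda-\int_{\T^3}(g-\tilde g)^2\tilde\rho\,dx\,.
\]
Therefore $\Lambda(F)=\lambda$, and $\rho$ is a maximizer.
\end{proof}

Let $\phi$ be a smooth periodic solution of \eqref{e:KS}, and put $U=\frac25\phi$. Then
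\begin{align}\label{e:U}
\partial_tU+v\cdot\nabla U+\tfrac54|\nabla U|^2+\Delta^2U+\Delta U=0\,.
\end{align}
For $\eps\in\{0,1\}$ we define
\[
\lambda_\eps(t)=\Lambda\big(\Delta U(t)-\eps U(t)\big)\,.
\]
The choice $\eps=1$ is needed only in Section~\ref{s:uniform}. It is clear from \eqref{e:Lambda} that $\bar F\leq\Lambda(F)\leq\max F$ and that $\Lambda$ is $1$-Lipschitz in the supremum norm. So $\lambda_\eps$ is locally Lipschitz, and $\lambda_0\geq0$. At a given time let $\rho$ and $g$ be as in Lemma~\ref{l:maximizer}, and set $W=2g-U$. Equation \eqref{e:EL} becomes
\begin{align}\label{e:split}
U=2g-W\,,\qquad \Delta W=g^2-\lambda_\eps-\eps U\,.
\end{align}
We use the notation of Section~\ref{s:coercive} for this pair $(\rho,W)$. For $\eps=0$, integrating \eqref{e:split} shows that
\begin{align}\label{e:L1}
\norm{g}_{L^2}^2=|\T^3|\lambda_0\,,\qquad \norm{\Delta W}_{L^1}\leq2|\T^3|\lambda_0\,.
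\end{align}

\begin{proposition}\label{p:riccati}
For every smooth periodic solution and almost every $t$,
\begin{align}\label{e:riccati}
\lambda_0'\leq C-\tfrac19c_0\lambda_0^2\,.
\end{align}
The constant $C$ depends only on the periods and on $\norm{v}_{C^2}$, and is absolute if $v=0$.
\end{proposition}

The proof is given at the end of the section. We first show how the main theorem follows.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose first that $\phi_0$ is smooth. By \eqref{e:riccati} and comparison of ordinary differential equations, $\lambda_0(t)\leq C(1+1/t)$ as long as the solution exists, with $C$ independent of $\phi_0$. The Green function of $\Delta$ on $\T^3$ is square integrable. Hence \eqref{e:split} and \eqref{e:L1} give
\[
\norm{U-\bar U}_{L^2}\leq2\norm{g}_{L^2}+C\norm{\Delta W}_{L^1}\leq C\big(\lambda_0^{1/2}+\lambda_0\big)\,,
\]
which proves \eqref{e:universal}. By Lemma~\ref{l:gradient}, applied on translated time intervals, $\nabla\phi$ stays bounded, so the solution is global. Moreover, for all $n$ and $\tau>0$,
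\begin{align}\label{e:Cn}
\sup_{t\geq\tau}\norm{\phi(t)-\bar\phi(t)}_{C^n}\leq C_{n,\tau}\,,
\end{align}
independently of $\phi_0$.

To pass to $L^2$ data we use $\norm{\nabla\phi}_{L^4}\leq C\norm{\phi}_{L^2}^{1/8}\norm{\Delta\phi}_{L^2}^{7/8}$ and Young's inequality, which give
\begin{align}\label{e:energy}
\frac{d}{dt}\norm{\phi}_{L^2}^2+\norm{\Delta\phi}_{L^2}^2\leq C\big(1+\norm{\phi}_{L^2}^2\big)^5\,.
\end{align}
Smooth solutions with $\norm{\phi_0}_{L^2}\leq R$ are thus uniformly bounded in $L^2$ for a time depending on $R$. Lemma~\ref{l:gradient} and \eqref{e:Cn} then give $\norm{\nabla\phi(t)}_{L^\infty}\leq C_R(1+t^{-5/8})$ for all $t>0$. The difference $\psi=\phi-\tilde\phi$ of two such solutions satisfies
\[
\partial_t\psi+\big(v+\tfrac12\nabla\phi+\tfrac12\nabla\tilde\phi\big)\cdot\nabla\psi+\Delta^2\psi+\Delta\psi=0\,.
\]
Since $\norm{\nabla\psi}_{L^2}^2\leq\norm{\psi}_{L^2}\norm{\Delta\psi}_{L^2}$, it follows that
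\begin{align}\label{e:difference}
\frac{d}{dt}\norm{\psi}_{L^2}^2\leq C_R(1+t^{-5/6})\norm{\psi}_{L^2}^2\,.
\end{align}
The coefficient is locally integrable. The solution map therefore extends to a locally Lipschitz map from $L^2$ to $C([0,T];L^2)$ for each $T$. By \eqref{e:Cn} the limits are smooth solutions for $t>0$. They satisfy \eqref{e:universal} and \eqref{e:Cn}, and lie in $L^2(0,T;H^2)$ by \eqref{e:energy}. Any other solution in the stated class coincides, after each time $\tau>0$, with the smooth solution issued from its value at $\tau$. Letting $\tau\to0$ and using the continuity of the solution map proves uniqueness.

Finally, \eqref{e:KS} is invariant under adding constants, so $\phi_0\mapsto\phi(t)-\bar\phi(t)$ is a continuous semigroup on the mean free subspace of $L^2$. By \eqref{e:Cn}, for $t\geq1$ it maps the whole space into one compact set. The $\omega$-limit set of a compact absorbing set is a compact global attractor \cite[Chapter I, Theorem 1.1]{Tem}.
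\end{proof}

It remains to prove Proposition~\ref{p:riccati}. The derivative of $\lambda_\eps$ can be computed exactly.

\begin{lemma}\label{l:derivative}
At every time at which $\lambda_\eps$ is differentiable,
\begin{align}\label{e:derivative}
\lambda_\eps'=-2\cD+2\av{|\xi|^2}-\tfrac54\eps\av{|\nabla U|^2-4\xi\cdot\nabla U}-\av{(g-\eps)\,v\cdot\nabla U}\,.
\end{align}
\end{lemma}

\begin{proof}
Put $F=\Delta U-\eps U$, and freeze the maximizer $\rho$ at the time in question. The function $t\mapsto\int(F(t)\rho-(\Delta\rho)^2/\rho)\,dx$ touches $\lambda_\eps$ from below at that time, so the two derivatives agree. By \eqref{e:U} and \eqref{e:basic},
\begin{align}\label{e:envelope}
\lambda_\eps'=\av{\partial_tF}=-\av{\Delta^2F}-\av{\Delta F}-\tfrac54\av{(g-\eps)|\nabla U|^2}-\av{(g-\eps)\,v\cdot\nabla U}\,.
\end{align}
We have $F-\lambda_\eps=2\ell-2m-g^2$ and $\Delta^2\rho=\Delta(g\rho)=(\ell+m+g^2)\rho$. Using \eqref{e:basic} again,
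\begin{align*}
\av{\Delta^2F}&=\av{(\ell+m+g^2)(2\ell-2m-g^2)}=\av{2\ell^2-2m^2+g^2\ell}=2\av{\ell^2-m^2-g|\xi|^2}\,,\\
\av{\Delta F}&=\av{g(2\ell-2m-g^2)}=-2\av{|\xi|^2}\,.
\end{align*}
For the nonlinear term, \eqref{e:split} gives
\[
\av{g|\nabla W|^2}=\av{\Delta|\nabla W|^2}=\av{2|\nabla^2W|^2+4g\,\xi\cdot\nabla W-2\eps\nabla W\cdot\nabla U}\,.
\]
When we expand $|\nabla U|^2=|2\xi-\nabla W|^2$, the terms $g\,\xi\cdot\nabla W$ cancel. Thus
\[
\av{(g-\eps)|\nabla U|^2}=\av{2|\nabla^2W|^2+4g|\xi|^2}+\eps\av{|\nabla U|^2-4\xi\cdot\nabla U}\,.
\]
Substituting these three formulas in \eqref{e:envelope} gives \eqref{e:derivative}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:riccati}]
Take $\eps=0$ in \eqref{e:derivative}. Since $\rho\,dx$ is a probability measure, H\"older's inequality gives
\begin{align}\label{e:xi}
\av{|\xi|^2}=-\av{g\ell}\leq\cE^{3/4}\,.
\end{align}
By \eqref{e:basic} and \eqref{e:split}, the transport term equals
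\[
-\av{g\,v\cdot\nabla U}=\av{\Delta(v\cdot\nabla W)-2g\,v\cdot\xi}=\av{\Delta v\cdot\nabla W+2\nabla v:\nabla^2W}\,.
\]
The gradient of the Green function is integrable, so \eqref{e:L1} and Corollary~\ref{c:coercive} give $\norm{\nabla W}_{L^1}\leq C\lambda_0\leq C\cE^{1/2}$. Furthermore $\norm{\Delta\rho}_{L^2}^2\leq\norm{\rho}_{L^\infty}\av{g^2}$. As $\norm{\rho}_{L^1}=1$, the Gagliardo-Nirenberg inequality yields
\[
\norm{\rho}_{L^\infty}\leq C+C\norm{\Delta\rho}_{L^2}^{6/7}\leq C+C\big(\norm{\rho}_{L^\infty}\cE^{1/2}\big)^{3/7}\,,
\]
and hence $\norm{\rho}_{L^\infty}\leq C(1+\cE^{3/8})$. Together with Corollary~\ref{c:coercive}, these estimates give
\[
\lambda_0'\leq-2c_0\cE+2\cE^{3/4}+C\norm{v}_{C^2}\big(\cE^{1/2}+\cE^{7/8}\big)\leq C-c_0\cE\leq C-\tfrac19c_0\lambda_0^2\,.
\]
The periods enter only through the transport term.
\end{proof}

\section{Bounds independent of the periods and global existence in the whole space}\label{s:uniform}
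In this section $v=0$, and no constant depends on the periods. We work with $\lambda_1$, which also controls the height of the solution.

\begin{lemma}\label{l:lambda1}
There is an absolute constant $C_0$ such that every smooth periodic solution satisfies $\lambda_1(t)\leq\lambda_1(0)+C_0t$.
\end{lemma}

\begin{proof}
By \eqref{e:split} with $\eps=1$, we have $\cR=-\av{g\,p\cdot\nabla U}$. Proposition~\ref{p:coercive} and Lemma~\ref{l:derivative} give
\begin{align*}
\lambda_1'&\leq-2c_0\cE+2\av{|\xi|^2}+\av{-\tfrac54|\nabla U|^2+\big(5|\xi|+3|g|P^{1/2}\big)|\nabla U|}\\
&\leq-2c_0\cE+C\av{|\xi|^2+g^2P}\,.
\end{align*}
The last average is at most $2\cE^{3/4}$, by \eqref{e:xi} and H\"older's inequality. Hence $\lambda_1'\leq C_0$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:extensive}]
After a shift in time we may assume that $\phi_0$ is smooth. The inequality $\Lambda(F)\geq\bar F$ gives $-\bar U\leq\lambda_1$. Integrating \eqref{e:U} in space and time, we obtain
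\[
\frac54\int_0^T\overline{|\nabla U|^2}\,dt=\bar U(0)-\bar U(T)\leq\bar U(0)+\lambda_1(0)+C_0T\,.
\]
Since $\frac54|\nabla U|^2=\frac15|\nabla\phi|^2$, the theorem holds with $C_*=5C_0$.
\end{proof}

For the whole space we need a local version of the $L^2$ bound.

\begin{lemma}\label{l:uloc}
Every smooth periodic solution satisfies $\norm{\phi(t)}_{\uloc}\leq C(1+\norm{\phi_0}_{C^2}+t)$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Put $N=1+\norm{\phi_0}_{C^2}+t$. Let $\chi$ be the multiple of $\exp(-\sqrt{1+|x|^2})$ with integral one on $\R^3$. Then $|\nabla\chi|+|\nabla\Delta\chi|\leq C\chi$, and \eqref{e:U} gives
\[
\partial_t(\chi*U)\leq\chi*\big(C|\nabla U|-\tfrac54|\nabla U|^2\big)\leq C\,.
\]
So $\chi*U\leq CN$ everywhere, and in particular $\bar U\leq CN$. Since $\lambda_1\geq-\bar U$ and $\lambda_1(0)\leq C\norm{\phi_0}_{C^2}$, Lemma~\ref{l:lambda1} shows that $|\lambda_1|\leq CN$.

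Let $\Gamma(x)=\exp(-|x|)/(4\pi|x|)$ be the kernel of $(1-\Delta)^{-1}$. Equation \eqref{e:EL} with $F=\Delta U-U$ can be written as
\begin{align}\label{e:representation}
U=2g+\Gamma*(g^2-2g)-\lambda_1\,.
\end{align}
The function $\tilde\chi=\chi*\Gamma$ has integral one. Also $\tilde\chi\geq c\chi$, because $\chi(x-x')\geq\exp(-|x'|)\chi(x)$. Convolving \eqref{e:representation} with $\chi$ gives
\[
\tilde\chi*g^2=\chi*U+\lambda_1+2(\tilde\chi-\chi)*g\leq CN+C(\tilde\chi*g^2)^{1/2}\,.
\]
Hence $\norm{g}_{\uloc}^2\leq CN$. As $\Gamma$ is locally square integrable, Minkowski's inequality gives
\[
\norm{\Gamma*(g^2-2g)}_{L^2(B(x,1))}\leq C\int_{\R^3}\exp(-|x-x'|)\big(1+g(x')^2\big)\,dx'\leq CN\,.
\]
The lemma now follows from \eqref{e:representation}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:R3}]
Choose smooth functions $\phi_0^{(n)}$, of period $4n$ in each variable, that agree with $\phi_0$ for $|x|\leq n$ and are bounded in every $C^k$ uniformly in $n$. Let $\phi^{(n)}$ be the global solutions given by Theorem~\ref{t:main}, and fix $T<\infty$. The gradients $\nabla\phi^{(n)}$ are bounded on $[0,T]\times\R^3$ uniformly in $n$. For short times this is the local theory, and for later times it follows from Lemmas~\ref{l:uloc} and~\ref{l:gradient}. By Duhamel's formula, $\phi^{(n)}$ and each of its derivatives are then bounded on $[0,T]\times\R^3$ uniformly in $n$. The Arzel\`a-Ascoli theorem and a diagonal argument give a limit that solves \eqref{e:KS} on $[0,\infty)\times\R^3$, has initial value $\phi_0$, and obeys the same bounds. Uniqueness is part of the local theory.
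\end{proof}

\end{document}
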